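\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\Amp{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Global rigidity of the periodic Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a periodic Fermi--Pasta--Ulam--Tsingou chain with sufficiently many particles, whose analytic potential has a nonzero cubic or quartic term, is analytically Liouville integrable near its equilibrium only if it is the Toda lattice. No closeness to the Toda potential is assumed. If the mean spacing may vary, the condition on the potential can be dropped, and the only integrable chains are the Toda and the harmonic ones.
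\end{abstract}

\section{Introduction and the main results}

The chain of Fermi, Pasta, Ulam and Tsingou \cite{FPU}, with $N$ particles, periodic boundary conditions and mean spacing $\ell$, has the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{j\in\Z/N}\Big(\frac{p_j^2}{2}+V(\ell+q_{j+1}-q_j)\Big),\qquad \sum q_j=\sum p_j=0 .
\end{equation}
It is integrable if $V$ is quadratic, and also if $V$ is a \emph{Toda potential} $c_1e^{c_2r}+c_3r+c_4$, see \cite{Fl,He}. It is a folklore question whether there are other examples.

For the infinite lattice, equations with local higher symmetries have been classified \cite{Ya}, but the integrals of a finite chain need not be local. Non-integrability is known for special polynomial potentials, by monodromy methods (see, e.g., \cite{YU}). Near the equilibrium the first candidate for an obstruction gives nothing: by Rink \cite{Ri} and Henrici and Kappeler \cite{HK}, the normal form of order four is integrable for every $V$ and $N$. The work closest to ours is by Kaloshin, Koval and Tsodikovich \cite{KKT}. They prove a rigidity theorem for deformations of the Toda potential, by comparing the actions of periodic orbits on one invariant torus.

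Here we answer the question for long chains, with no perturbative assumption. Integrability means the existence of analytic commuting integrals in an arbitrarily small neighborhood of the equilibrium (Definition \ref{def:int}), for a single value of $N$.

\begin{theorem}\label{thm:main}
There is an absolute constant $N_0$ with the following property. Let $N\ge N_0$, and let $V$ be real analytic near $\ell$, with
\begin{equation}\label{eq:nondeg}
V''(\ell)>0,\qquad \big(V'''(\ell),V''''(\ell)\big)\neq(0,0).
\end{equation}
Then the chain \eqref{eq:H} is integrable if and only if $V$ is a Toda potential.
\end{theorem}

The first step of the proof works in an explicit range of $N$, and has consequences of its own. Write $v_m=V^{(m)}(\ell)/V''(\ell)$.

\begin{theorem}\label{thm:explicit}
Suppose that $N$ does not divide $55440=2^4\cdot3^2\cdot5\cdot7\cdot11$.
\begin{enumerate}
\item[(a)] If $V$ is real analytic, \eqref{eq:nondeg} holds and the chain is integrable, then
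\begin{equation}\label{eq:jet}
(v_4-v_3^2)(v_4-2v_3^2)=0,\qquad v_6-7v_3v_5+13v_3^2v_4-7v_3^4=0 .
\end{equation}
In particular, the classical chain with $V=\frac{r^2}{2}+\frac{\alpha r^3}{6}+\frac{\beta r^4}{24}$ and $\ell=0$ is integrable only for $\alpha=\beta=0$.
\item[(b)] Let $V$ be real analytic with $V''>0$ on an open interval. If the spacings $\ell$ for which the chain is integrable accumulate inside the interval, then $V$ is quadratic or a Toda potential.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} needs some lower bound on $N$: for $N=3$, $V=\sin^{-2}r$ and $\ell=\pi/3$ one gets the integrable Sutherland system. We do not determine the best $N_0$. We also leave open the case of a single spacing at which $V'''$ and $V''''$ both vanish. Since we use analytic integrals and long chains, we do not claim to recover the theorem of \cite{KKT}.
\end{remark}

The idea of testing integrability on resonant orbits is one that Tsodikovich \cite{Ts} used for symplectic billiards, following Avila, De Simoi and Kaloshin \cite{ADK}. There, a deformation of an ellipse is summed along resonant orbits, integrability controls the Fourier coefficients of the sum, and the best approximating ellipse can be improved unless it is the table itself. For us the resonant orbits are standing waves, and the model is the Toda potential with the highest order of contact with $V$. Small amplitude takes the place of closeness to the model, and this makes the result global.

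Liouville integrability does allow some resonant tori to break up, so the Fourier coefficients need not vanish one at a time. We deal with this by an argument of Kozlov and Treshchev \cite{KT} (see \cite{Co} for rational integrals). Testing integrability on resonant amplitudes goes back to Zakharov and Schulman \cite{ZS}, and six-wave resonances of the chain were proposed as a mechanism of thermalization in \cite{OVPL}.

\textbf{Structure of the paper:} Section \ref{sec:bg} introduces coordinates and collects the results we quote. Section \ref{sec:proof} opens with a plan of the argument and contains the proofs of both theorems.

\section{Background}\label{sec:bg}

We fix the notion of integrability, describe the linear waves and the normal form, and state some facts about analytic sets.

\subsection{Integrability}

\begin{definition}\label{def:int}
The chain is \emph{integrable} if, in a connected neighborhood of $q=p=0$, it has $N-1$ real analytic first integrals in involution whose differentials are independent at some point.
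\end{definition}

Put $r_j=q_{j+1}-q_j$. Adding an affine function to $V$ does not change the motion. After a rescaling and a translation we may thus assume that $\ell=0$ and
\[V(r)=\frac{r^2}{2}+\sum_{m\ge3}v_m\frac{r^m}{m!}.\]
We write
\[\alpha=v_3,\qquad d_m=v_m-\alpha^{m-2}\quad(m\ge4).\]
The $d_m$ are the derivatives at $0$ of $V-V_T$, where $V_T=\alpha^{-2}(e^{\alpha r}-1-\alpha r)$, or $V_T=r^2/2$ if $\alpha=0$. Condition \eqref{eq:nondeg} becomes $(\alpha,d_4)\ne(0,0)$.

\subsection{Waves}

A \emph{wave} is an angle $\theta\in\frac{\pi}{N}\Z$, taken modulo $2\pi$, with $\sin\theta\neq0$. We write $\theta'=\theta+\pi$. The waves $\theta,-\theta$ are \emph{opposite}, and $\{\pm\theta,\pm\theta'\}$ is the \emph{mode} of $\theta$. The formulas
\[r_j=\sum_\theta a_\theta e^{2\ii j\theta},\qquad p_j=\sum_\theta a_\theta e^{\ii(2j-1)\theta}\]
define linear coordinates $a_\theta$ on the complexified phase space. The function $h=H/N$ has quadratic part $h_2=\sum_\theta a_\theta a_{-\theta}$. With $g(r)=V'(r)-r$, the equations of motion are
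\begin{equation}\label{eq:motion}
\dot a_\theta=\ii\sin\theta\,\frac{\partial h}{\partial a_{-\theta}}
=\ii\sin\theta\Big(2a_\theta+\frac1N\sum_j g(r_j)e^{-2\ii j\theta}\Big).
\end{equation}
Equivalently, $\ddot r=\Delta(r+g(r))$, where $\Delta$ is the second difference in $j$.

Let $W$ be a list of waves. Repetitions are allowed, and a sublist means a subset of the positions. Set
\[w_W=\sum_{\theta\in W}\sin\theta,\qquad s_W=\sin\Big(\sum_{\theta\in W}\theta\Big).\]
We call $W$, and the monomial $\prod_{\theta\in W}a_\theta$, \emph{resonant} if $w_W=s_W=0$. We call $W$ \emph{on shell} if $w_W^2=s_W^2\neq0$. This happens exactly when one more wave completes $W$ to a resonant list, and that wave is then unique. If $W$ is not on shell, put
\[G_W=\frac{s_W^2}{w_W^2-s_W^2}\quad\text{if } s_W\ne0,\qquad G_W=0\quad\text{if } s_W=0 .\]
For a pair $(\theta,\varphi)$ we have $w^2-s^2=4\sin^2\frac{\theta+\varphi}{2}\sin\theta\sin\varphi$. Hence no pair is on shell, and
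\begin{equation}\label{eq:pair}
G_{(\theta,\varphi)}=\frac{1+\cos(\theta+\varphi)}{2\sin\theta\sin\varphi}
=\frac12\Big(\frac{1}{\sin\theta\sin\varphi}+\cot\theta\cot\varphi-1\Big)\qquad(\varphi\ne-\theta).
\end{equation}
For an opposite pair $G=0$, while the right-hand side equals $-\sin^{-2}\theta$.

\subsection{Normal forms}

The chain is invariant under the shift $j\mapsto j+1$ and the reflection $(q_j,p_j)\mapsto(-q_{-j},-p_{-j})$. The reflection exchanges $a_\theta$ and $a_{\pi-\theta}$, up to phase factors. By a \emph{change of variables} we mean a real analytic symplectic germ that is tangent to the identity and commutes with both symmetries. A \emph{normal form} is a function $K=h\circ\Psi$, with $\Psi$ a change of variables, that contains only resonant monomials.

\begin{lemma}\label{lem:nf}
Suppose that the chain is integrable, and that a change of variables makes all terms of $h$ of degree at most $R$ resonant. Then there is a convergent normal form $K$ with the same terms of degree at most $R$. All analytic first integrals of $K$ are invariant under the torus $\mathbb T$ obtained as the closure of the flow of $h_2$.
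\end{lemma}

\begin{proof}
Zung \cite{Zu} proved that an analytic Hamiltonian which is analytically Liouville integrable near an equilibrium has a convergent Birkhoff normalization. So the semisimple part of the vector field of $h$ is analytic, and the closure of its flow is an analytic symplectic torus action. By uniqueness of the Jordan decomposition this action commutes with the symmetries, and in the given variables it is linear up to $O(|a|^R)$. Bochner's averaging and the equivariant Darboux theorem linearize the resulting compact group by a symplectic map $a+O(|a|^R)$. This gives $K$. A function annihilated by the vector field is annihilated by its semisimple part, as one sees on each space of jets.
\end{proof}

\subsection{Limits of analytic sets}

``Definable'' means globally subanalytic. We use the following results.
\begin{enumerate}
\item[(F1)] Definable sets are closed under first order operations and admit definable choice functions. A bounded definable function of one variable has one-sided limits \cite{DM}. In a definable family of sets of dimension at most $k$, the $k$-dimensional measure inside any ball of radius $R$ is at most $CR^k$, with $C$ depending only on the family \cite{YC}.
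\item[(F2)] (Bishop, Stoll; see \cite{Ch}.) A sequence of complex analytic sets of pure dimension $k$, with locally bounded volumes, has a subsequence converging to an analytic set of pure dimension $k$ (possibly empty). The integration currents converge to a positive chain with this support. An analytic subset of $\C^n$ of pure dimension $k$ and volume growth $O(R^{2k})$ is algebraic.
\item[(F3)] A holomorphic form that vanishes on the regular part of an analytic set vanishes on every submanifold of that set. This follows from Whitney's condition (a).
\item[(F4)] (Bonnet \cite{Bo}.) If every orbit of an algebraic vector field on a smooth irreducible complex affine variety of dimension $n$ lies in an algebraic set of dimension at most $k$, then the field has $n-k$ algebraically independent rational first integrals.
\end{enumerate}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:explicit}}\label{sec:proof}

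The argument has four steps.
\begin{enumerate}
\item We isolate three standing waves, and express the relevant coefficients of the normal form as sums over trees (Lemmas \ref{lem:triple} and \ref{lem:tree}).
\item We show that integrability forbids two particular Fourier coefficients, taken with respect to the positions of the standing waves, to be nonzero together (Lemma \ref{lem:key}).
\item We apply this in degrees six and eight. Degree six gives Theorem \ref{thm:explicit}, and the two together give $d_4=d_5=0$.
\item We show that no later $d_m$ can be the first nonzero one (Lemma \ref{lem:approx}).
\end{enumerate}

\subsection{Three standing waves}

Let $b\in\{2,3\}$, and let $M$ be a prime power dividing $N$ such that
\begin{equation}\label{eq:M}
M/\gcd(M,2)>b^2(b+1).
\end{equation}
For $\theta=\pi k/M$ with $\gcd(k,M)=1$, we call $(\theta_1,\theta_2,\theta_3)=(\theta,b\theta,b^2\theta)$ a \emph{$b$-triple}. By \eqref{eq:M} its three modes are distinct, and each has four waves. Put
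\[s_i=\sin\theta_i,\qquad \mu_1=(b,-1,0),\qquad \mu_2=(0,b,-1).\]

\begin{lemma}\label{lem:triple}
A $b$-triple has the following properties.
\begin{enumerate}
\item[(i)] The numbers $s_1,s_2,s_3$ are independent over $\Q$. If $\varphi\in\frac{\pi}{M}\Z$ is a wave outside the three modes, then $\sin\varphi$ is not in their $\Q$-span.
\item[(ii)] If $0\ne\nu\in\Z^3$, $\sum|\nu_i|\le b+1$ and $2\sum\nu_i\theta_i\in\pi\Z$, then $\nu\in\{\pm\mu_1,\pm\mu_2\}$.
\item[(iii)] If $b=2$, the numbers $\sin2\theta_i$ are independent over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ is a power of two, $\zeta=e^{\ii\pi/M}$ has degree $M$. So the numbers $2\ii\sin\frac{\pi j}{M}=\zeta^j+\zeta^{M-j}$, $1\le j\le M/2$, are independent, which gives (i) and (iii).

Let $M$ be a power of an odd prime $p$. Then $\sin\frac{\pi j}{M}=\pm\sin\frac{2\pi l}{M}$ for $2l\equiv j \pmod M$. A failure of (i) gives a nonzero odd function $c:\Z/M\to\Q$ with $\sum c(l)e^{2\pi\ii l/M}=0$, supported on $\pm l_0,\pm bl_0,\pm b^2l_0$ and one more pair $\pm l_1$. Here $l_0$ is a unit. By the form of the cyclotomic polynomial, $c$ is constant on cosets of $\frac Mp\Z$. A coset on which $c\ne0$ is disjoint from its negative, so $p\le4$. If $p=3$, such a coset meets two of the first three pairs. Then $M/3$ divides a positive integer not exceeding $b^2+b$, which \eqref{eq:M} excludes. This proves (i). Replacing $k$ by $2k$ gives (iii).

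In (ii), \eqref{eq:M} forces $\nu_1+b\nu_2+b^2\nu_3=0$. So $\nu=x\mu_1+y\mu_2$ with integers satisfying $b|x|+|by-x|+|y|\le b+1$, and the claim follows.
\end{proof}

Let $E\cong\C^{12}$ be the symplectic subspace on which all coordinates outside the three modes vanish. By (i), no resonant monomial has exactly one factor outside these modes. Hence $E$ is invariant for every normal form $K$. On $E$ set
\[I_i=\frac{a_{\theta_i}a_{-\theta_i}}{s_i},\quad I_i'=\frac{a_{\theta_i'}a_{-\theta_i'}}{s_i},\quad
X_i=a_{\theta_i}a_{\theta_i'},\quad X_i^*=a_{-\theta_i}a_{-\theta_i'},\]
and $J_i=I_i+I_i'$, $L_i=I_i-I_i'$. A real point with $L=0$ is a superposition of three standing waves, whose positions are recorded by $\arg X_i$.

Again by (i), $\mathbb T$ acts on $E$ as the torus generated by $J_1,J_2,J_3$, and each resonant monomial on $E$ is a product of the $I_i,I_i',X_i,X_i^*$. Since $X_iX_i^*=s_i^2(J_i^2-L_i^2)/4$, the part of $K|_E$ of degree $2n$ has the form
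\begin{equation}\label{eq:K}
\sum_{\nu}c_{n,\nu}(J,L)X^\nu,\qquad \nu\in\Z^3,\quad \sum|\nu_i|\le n,\quad 2\sum\nu_i\theta_i\in\pi\Z,
\end{equation}
with polynomials $c_{n,\nu}$. There are no terms of odd degree. The terms with $\nu\ne0$ will be called \emph{phase dependent}. By (ii), they have degree at least $2b+2$. The reflection exchanges $I_i$ with $I_i'$, and $X_i$ with a multiple of $X_i^*$. Therefore $c_{n,0}$ is even in $L$, and the set
\[\Sigma_n=\{\nu\ne0: c_{n,\nu}(J,0)\not\equiv0\}\]
is symmetric about the origin. The equations of motion on $E$ give
\begin{equation}\label{eq:reduced}
\dot J_i=0,\qquad \dot X_i=2\ii X_i\,\partial_{L_i}K,\qquad \dot L_i=-2\ii X_i\,\partial_{X_i}K .
\end{equation}

We next compute coefficients of $K$. Call a resonant list $W$ of length $n\geq 4$ \emph{simple} if no sublist of length between $2$ and $n-2$ is on shell. Consider the trees whose leaves are the positions of $W$ and whose other vertices have valence at least three. Give a vertex of valence $m\ge 3$ the weight $v_m$. Give an inner edge the weight $G_B$, where $B$ is the set of leaves on either side of it. Let $\Amp(W)$ be the sum, over all trees, of the products of the weights. These definitions also make sense for complex angles with nonzero sines.

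\begin{lemma}\label{lem:tree}
Let $W=(\varphi_1,\dots,\varphi_n)$ be simple.
\begin{enumerate}
\item[(i)] If $W$ consists of waves, then $\partial^nK/\partial a_{\varphi_1}\cdots\partial a_{\varphi_n}(0)=\Amp(W)$ for every normal form $K$.
\item[(ii)] If $W$ consists of complex angles, no two of them opposite, then $\Amp(W)=0$ for $V=V_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over the algebra $\C[\eps_1,\dots,\eps_{n-1}]/(\eps_l^2)$. Put $B_0=\{1,\dots,n-1\}$, $\eps_B=\prod_{l\in B}\eps_l$ and $e_l=\exp(2\ii j\varphi_l+2\ii t\sin\varphi_l)$.

(i) Take the solution of the linear equations in which the wave $\varphi_l$ has amplitude $\eps_l$, $l\in B_0$. As $W$ is simple, it solves the equations of $K$ after one correction. Namely, with $\varphi=-\varphi_n$, we add to $a_\varphi$ the term $\ii\sin\varphi\cdot D\,t\,e^{2\ii t\sin\varphi}\eps_{B_0}$, where $D$ is the derivative in question.

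Return to the original variables. By equivariance under the shift, for $B\ne B_0$ the coefficient of $\eps_B$ in $r_j$ is $\rho_B\prod_{l\in B}e_l$, with $\rho_{\{l\}}=1$. The equation $\ddot r=\Delta(r+g(r))$ reads
\begin{equation}\label{eq:rec}
(w_B^2-s_B^2)\rho_B=s_B^2g_B,\qquad g_B=\sum_{m\ge2}v_{m+1}\sum_{\{B_1,\dots,B_m\}}\rho_{B_1}\cdots\rho_{B_m},
\end{equation}
where the inner sum is over partitions of $B$. If $s_B=0$ then $\rho_B=0$, because $\sum r_j=0$. So $\rho_B=G_Bg_B$ for $2\le|B|\le n-2$, and iterating gives $g_{B_0}=\Amp(W)$. Comparing the terms proportional to $t$ in the solution of \eqref{eq:motion} gives $D=g_{B_0}$.

(ii) We may assume $\alpha\ne0$. By Hirota \cite{Hi}, the infinite Toda lattice has the solutions $r=\alpha^{-1}\Delta\log\tau$, where
\[\tau=\sum_{B\subseteq B_0}\ \prod_{l\in B}\gamma_le_l\prod_{\substack{l,m\in B\\ l<m}}\frac{\sin^2\frac{\varphi_l-\varphi_m}{2}}{\sin^2\frac{\varphi_l+\varphi_m}{2}}\]
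and the $\gamma_l$ are arbitrary. This is an analytic identity in the parameters, so it holds for complex angles. Take $\gamma_l=-\alpha\eps_l/(4\sin^2\varphi_l)$. We obtain numbers $\rho_B$, each containing the factor $s_B^2$, that satisfy \eqref{eq:rec} for all $B$, including $B_0$. As $B_0$ is on shell, $g_{B_0}=0$.
\end{proof}

By \eqref{eq:pair}, $\Amp(\theta,\theta,-\theta,-\theta)=d_4+\alpha^2\sin^{-2}\theta$, and $\Amp(\theta,-\theta,\varphi,-\varphi)=d_4$ for $\varphi\neq\pm\theta$. So the quartic part of $K|_E$ is
\[\sum_i\Big(\frac{\alpha^2+d_4s_i^2}{4}(I_i^2+I_i'^2)+d_4s_i^2I_iI_i'\Big)+d_4\sum_{i<j}s_is_jJ_iJ_j .\]
Up to a function of $J$ this equals $\frac12\ip LL$, where
\begin{equation}\label{eq:form}
\ip xy=\frac14\sum_{i=1}^3A(\theta_i)x_iy_i,\qquad A(\theta)=\alpha^2-d_4\sin^2\theta .
\end{equation}

The term $\nu=\mu_1$ of degree $2b+2$ comes from the monomial $X_1^bX_2^*$. Its list $W_b(\theta)$ consists of $b$ copies of $\theta$, $b$ copies of $\theta'$, and the waves $-b\theta$, $(-b\theta)'$. This list is simple. Indeed, an on shell sublist of length between $2$ and $2b$ would be completed to a resonant monomial on $E$ of degree between $3$ and $2b+1$. Such a monomial is a product of at least two of the $I_i,I_i'$, so the sublist would contain an opposite pair. But $W_b(\theta)$ has none. The same applies to $\mu_2$, and so
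\begin{equation}\label{eq:sigma}
\Sigma_{b+1}=\{\pm\mu_1,\pm\mu_2\}\quad\text{whenever}\quad \Amp(W_b(\theta))\,\Amp(W_b(b\theta))\ne0 .
\end{equation}

\subsection{Fourier coefficients of an integrable chain}

\begin{lemma}\label{lem:key}
Let the chain be integrable, let $K$ be a convergent normal form, and fix a $b$-triple with all $A(\theta_i)\neq0$. Suppose that $n\ge3$ and that $K|_E$ has no phase dependent terms of degree less than $2n$. Then:
\begin{enumerate}
\item[(i)] $\Sigma_n\neq\{\pm\mu_1,\pm\mu_2\}$;
\item[(ii)] if all $A(\theta_i)>0$, then $\Sigma_n$ does not contain both $\mu_1$ and $\mu_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $J^0$ such that $u_\nu=c_{n,\nu}(J^0,0)\ne0$ for all $\nu\in\Sigma_n$, and substitute
\begin{equation}\label{eq:scale}
J=\eps^2J^0,\qquad X=\eps^2Y,\qquad L=\eps^nP,\qquad (Y,P)\in(\C^*)^3\times\C^3 .
\end{equation}
A term of degree $2m$ with $l$ factors $L_i$ has order $\eps^{2m+l(n-2)}$. As $c_{m,0}$ is even in $L$, we get, locally uniformly in $(Y,P)$,
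\begin{equation}\label{eq:limit}
K|_E=\mathrm{const}(\eps)+\eps^{2n}\big(K_0+O(\eps)\big),\qquad K_0=\tfrac12\ip PP+U(Y),
\end{equation}
where $U=\sum_{\nu\in\Sigma_n}u_\nu Y^\nu$. By \eqref{eq:reduced}, after a change of time the motion of $(Y,P)$ converges to the Hamiltonian flow of $K_0$ in the canonical variables $(\log Y,P)$. We use the following fact, whose proof is postponed.

\begin{lemma}\label{lem:limit}
The flow of $K_0$ has three algebraically independent rational first integrals.
\end{lemma}

\emph{Leading terms.} Let $F$ be a rational integral, of degree $d$ in $P$. Then $F^\eta=\eta^dF(Y,P/\eta)=f+O(\eta)$ is an integral of $\frac12\ip PP+\eta^2U$. Its leading term $f$ is an integral of the free motion. Since the form \eqref{eq:form} is nondegenerate, a generic free orbit is Zariski dense in $(\C^*)^3\times\{P\}$. Hence $f=f(P)$.

We can choose three integrals $F=(F_1,F_2,F_3)$ whose leading terms satisfy $\det\partial f/\partial P\not\equiv0$. This is a version of Ziglin's lemma \cite{Zi}, and follows by counting. The polynomials of degree at most $R$ in three independent integrals form a space of dimension at least $R^3/6$. Their leading terms span a space of the same dimension. It consists of polynomials in $P$ of degree $O(R)$, divided by the $R$-th power of a fixed polynomial. If the differentials of all leading terms had rank at most two, restriction to a generic affine plane would be injective on this space. Its dimension would then be $O(R^2)$.

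\emph{Finitely many poles.} Let $\nabla=(Y_i\partial_{Y_i})_i$. There is a unique formal series $S=\sum_{j\ge1}\eta^{2j}S_j$ for which
\begin{equation}\label{eq:HJ}
\tfrac12\ip{y+\nabla S}{y+\nabla S}+\eta^2U\quad\text{is independent of }Y,
\end{equation}
where each $S_j$ is a Laurent polynomial in $Y$, with no constant term and with coefficients rational in $y\in\C^3$. It is found recursively, by dividing the coefficient of $Y^\nu$ by $\ip y\nu$. We claim that the poles of all the $S_j$ lie on finitely many hyperplanes.

The series $F^\eta(Y,y+\nabla S)$ is annihilated by the derivation $\ip{y+\nabla S}{\nabla}$. Its first coefficient depending on $Y$ would be annihilated by $\ip y\nabla$, which is impossible. So the series is independent of $Y$. Discard the finitely many hyperplanes on which $\det\partial f/\partial P$ vanishes, or on which the top degree part of a denominator of $F$ vanishes for all $Y$. Suppose that $S_j$ is the first term with a pole on another hyperplane $\Pi$. The coefficient of $\eta^{2j}$ shows that $\frac{\partial f}{\partial P}(y)\nabla S_j$ is the sum of a function of $y$ and a function regular at generic points of $(\C^*)^3\times\Pi$. So the polar part of $\nabla S_j$ is independent of $Y$. As $\nabla S_j$ has no constant term, this polar part is zero. The claim follows.

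\emph{Producing poles.} We now follow \cite{KT}. Suppose that a real linear functional has its strict maximum on $\Sigma_n$ at $\mu$, and its strict maximum on $\Sigma_n\setminus\R\mu$ at $\nu$. We claim that
\begin{equation}\label{eq:KT}
2\ip\mu\nu+j\ip\mu\mu=0\quad\text{for some integer }j\ge0 .
\end{equation}
The only way to write $j\mu+\nu$ as a sum of $j+1$ elements of $\Sigma_n$ is the obvious one. So the coefficient of $Y^{j\mu+\nu}$ in $S_{j+1}$ can be computed for $U=u_\mu Y^\mu+u_\nu Y^\nu$, to first order in $u_\nu$. Put $z=\eta^2u_\mu Y^\mu$. To order zero, $\nabla S=\psi(z)\mu$, where $\psi(0)=0$ and
\[\ip y\mu\psi+\tfrac12\ip\mu\mu\psi^2+z=0 .\]
Write the first order part of $S$ as $\eta^2u_\nu Y^\nu\phi$, and expand $\phi=\sum\phi_j\psi^j$. In the variable $\psi$, equation \eqref{eq:HJ} becomes
\[\psi\Big(\ip y\mu+\tfrac12\ip\mu\mu\psi\Big)\frac{d\phi}{d\psi}+\big(\ip y\nu+\ip\mu\nu\psi\big)\phi=-1 .\]
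Thus $\phi_0=-1/\ip y\nu$, and
\[\ip{y}{j\mu+\nu}\,\phi_j=-\Big(\ip\mu\nu+\frac{j-1}{2}\ip\mu\mu\Big)\phi_{j-1}.\]
If \eqref{eq:KT} fails, then $\phi_j$ has a pole on $\ip y{j\mu+\nu}=0$, while $\phi_0,\dots,\phi_{j-1}$ do not. The series $\psi=-z/\ip y\mu+\cdots$ has poles only on $\ip y\mu=0$. So the coefficient of $z^j$ in $\phi$ has a pole on $\ip y{j\mu+\nu}=0$. These hyperplanes are all distinct, a contradiction.

\emph{Conclusion.} Note that $\ip{\mu_1}{\mu_2}=-bA(\theta_2)/4\ne0$. If $\Sigma_n=\{\pm\mu_1,\pm\mu_2\}$, then \eqref{eq:KT} applies to both $(\mu_1,\mu_2)$ and $(\mu_1,-\mu_2)$. The two relations force $\ip{\mu_1}{\mu_2}=0$. This proves (i).

In (ii) the form is positive definite. Let $\mu$ be a longest element of $\Sigma_n$, and use a generic functional close to $\ip\mu\cdot$. Then \eqref{eq:KT} gives $\ip\mu\nu\le0$ for all $\nu\in\Sigma_n\setminus\R\mu$, and by symmetry $\ip\mu\nu=0$. Hence $S$ is the sum of the series for the part of $U$ on $\R\mu$ and the series for the rest of $U$. These two series have no common monomials, so the second one also has poles on finitely many hyperplanes, and we can repeat the argument. We find that any two non-proportional elements of $\Sigma_n$ are orthogonal. This proves (ii).
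\end{proof}

It remains to prove Lemma \ref{lem:limit}. The integrals of the chain may become dependent on $E$, so we pass to the limit in their level sets.

\begin{proof}[Proof of Lemma \ref{lem:limit}]
In the normal form variables, the integrals define a map $\Phi$ to $\C^{N-1}$, holomorphic near the closure of a ball $\mathcal B\subset\C^{2N-2}$. The fibers of $\Phi|_{\mathcal B}$ over regular values are complex Lagrangian submanifolds. By Lemma \ref{lem:nf}, they are tangent to the vector field of $K$ and to the generators of $\mathbb T$. By Sard's theorem their union is dense in $\mathcal B$.

The functions $(a_{\theta_i},X_i,J_i,L_i)$ are coordinates on the part of $E$ where all $X_i\ne0$. Fix $(Y^0,P^0)$, and let $x_\eps\in E$ be the point given by \eqref{eq:scale} and $a_{\theta_i}=\eps$, for small $\eps>0$. By (F1) we can choose, definably in $(\eps,\delta)$, a regular fiber $\Lambda_{\eps,\delta}$ that passes within distance $\delta$ of $x_\eps$. For each $x\in\mathcal B$, the distance from $x$ to $\Lambda_{\eps,\delta}$ has a limit as $\delta\to0$. Let $\Lambda_\eps$ be the set where this limit is zero. These sets form a definable family, and $x_\eps\in\Lambda_\eps$.

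By (F1) and (F2), $\Lambda_\eps$ is analytic, and the symplectic form vanishes on its regular part by the convergence of currents. As a limit of invariant sets, it is invariant under the local complex flows of the vector fields above. By (F3), $\Lambda_\eps\cap E$ is isotropic in $E$, so its dimension is at most six.

The set $\Lambda_\eps\cap E$ is invariant under the flows of $J_1,J_2,J_3$, and these are transversal to the slice $\{a_{\theta_i}=\eps,\ i=1,2,3\}$. So its intersection with the slice has dimension at most three. Intersect further with $\{J=\eps^2J^0\}$, and let $Z_\eps$ be the result, written in the variables $(Y,P)$. It is an analytic subset of a domain that exhausts $(\C^*)^3\times\C^3$ as $\eps\to0$. It contains $(Y^0,P^0)$ and is invariant under \eqref{eq:reduced}.

Embed $(\C^*)^3\times\C^3$ in $\C^9$ by $(Y,Y^{-1},P)$. Choose $k\le3$ and a sequence $\eps\to0$ along which $(Y^0,P^0)$ lies in the union of the $k$-dimensional components of $Z_\eps$. These unions are invariant too. Since the family $Z_\eps$ is definable, their volumes in a ball of radius $R$ are at most $CR^{2k}$. By (F2), a subsequence converges to an algebraic set of dimension $k$. By \eqref{eq:limit}, this set contains the orbit of $K_0$ through $(Y^0,P^0)$. The point was arbitrary, so (F4) finishes the proof.
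\end{proof}

\subsection{Terms of degree six and proof of Theorem \ref{thm:explicit}}

\begin{lemma}\label{lem:six}
For $\theta=\theta_1$ or $\theta=\theta_2$ in a $2$-triple,
\[\Amp(W_2(\theta))=d_6-7\alpha d_5+13\alpha^2d_4+d_4(d_4-\alpha^2)f(\theta),\]
where $f(\theta)=-4-\dfrac{1}{\cos2\theta\,(1+\cos2\theta)}$.
\end{lemma}

\begin{proof}
The list consists of $\varphi_i,\varphi_i'$, where $(\varphi_1,\varphi_2,\varphi_3)=(\theta,\theta,-2\theta)$. Below $\{i,j,k\}=\{1,2,3\}$. Put $x_i=\cot\varphi_i$, $y_k=x_ix_j$, $\xi=\sum x_i^2$ and $\upsilon=\sum y_i^2$. As $\sum\varphi_i=0$, we have $\sum y_i=1$.

By \eqref{eq:pair}, a pair $(\varphi_i,\varphi_i')$ has $G=-1$. A wave of index $i$ forms two pairs with the waves of index $j$, and these have
\[G=\tfrac12\Big(y_k-1\pm\sqrt{(1+x_i^2)(1+x_j^2)}\Big).\]
Summing over all fifteen pairs gives $\sum G=-7$ and $\sum G^2=7+2\xi+2\upsilon$. The sum of $G$ over the five pairs containing a given wave of index $i$ is $-2-y_i$, and the squares of these six sums add up to $32+2\upsilon$. So the sum of $G_BG_{B'}$ over unordered couples of disjoint pairs is
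\[\tfrac12\big(49+(7+2\xi+2\upsilon)-(32+2\upsilon)\big)=12+\xi .\]

Three waves with distinct indices have $s=0$, so $G=0$. A sublist formed by $\varphi_i,\varphi_i'$ and a wave of index $j$ has
\[G=\frac{\sin^2(\varphi_i-\varphi_k)}{\sin2\varphi_i\sin2\varphi_k}=\frac{(x_i-x_k)^2}{4y_j}=:\kappa_j,\]
and the sum of $G$ over the three pairs inside it is $y_k-2$. So the sum of $G$ over the splittings into two halves is $2\sum\kappa_j$, which equals $f(\theta)$. The sum of $G_BG_{B'}$ over $B\subset B'$ with $|B|=2$, $|B'|=3$ is
\[\sum_j2\kappa_j(y_i+y_k-4)=-\sum_j2\kappa_j(3+y_j)=-3f-\xi+1 .\]
Collecting the trees, we get
\[\Amp=v_6-7\alpha v_5+fv_4^2+(13-3f)\alpha^2v_4+\alpha^4C,\]
where $C$ comes from the trivalent trees and does not depend on $V$. Now subtract the same expression for $V_T$, which is zero by Lemma \ref{lem:tree}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
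(a) The number $N$ has a divisor $M$ which is a prime at least $13$, or one of $25,27,32,49,121$. It satisfies \eqref{eq:M} with $b=2$. Equations \eqref{eq:jet} say that
\[d_4(d_4-\alpha^2)=0,\qquad d_6-7\alpha d_5+13\alpha^2d_4=0 .\]
Suppose that one of them fails.

The function $f$ takes distinct values on the modes that occur in $2$-triples. Indeed, equal values on distinct modes would give $\cos2\theta+\cos2\varphi=-1$. Here $e^{2\ii\theta}$ is a root of unity of order greater than four, so a Galois conjugation makes $\cos 2\theta$ positive, and then $\cos2\varphi<-1$. By Lemma \ref{lem:six}, $\Amp(W_2(\cdot))$ therefore vanishes on at most one of these modes. The same holds for $A(\cdot)$, since $(\alpha,d_4)\ne(0,0)$.

We look for $k\in(\Z/M)^\times/\pm1$ for which the five numbers
\[A(\theta),\quad A(2\theta),\quad A(4\theta),\quad \Amp(W_2(\theta)),\quad\Amp(W_2(2\theta))\]
are nonzero. For odd $M$ there are at least six classes $k$, and each condition excludes at most one. For $M=32$ there are eight classes. The zero of $A$ excludes at most four of them, and the zero of $\Amp$ at most two. So such a $k$ exists, and \eqref{eq:sigma} contradicts Lemma \ref{lem:key}(i). This proves \eqref{eq:jet}.

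For the classical chain, the first equation of \eqref{eq:jet} gives $\beta=\alpha^2$ or $\beta=2\alpha^2$. The second then reads $6\alpha^4=0$ or $19\alpha^4=0$.

(b) If $V$ is not quadratic, the zeros of $V'''$ are isolated. By (a) and analyticity, \eqref{eq:jet} then holds for all $\ell$, and one of the two factors in its first equation vanishes identically. As functions of $\ell$, the $v_m$ satisfy $v_{m+1}=v_m'+v_3v_m$. If $v_4\equiv2v_3^2$, then $v_5=6v_3^3$ and $v_6=24v_3^4$, and the second equation gives $v_3\equiv0$, which was excluded. So $v_4\equiv v_3^2$. Then $v_3=(\log V'')'$ is constant, and $V$ is a Toda potential.
\end{proof}

\subsection{Terms of degree eight}

\begin{lemma}\label{lem:eight}
There is an absolute constant $M_0$ with the following property. If $N$ has a prime power divisor $M\ge M_0$, \eqref{eq:nondeg} holds and the chain is integrable, then $\alpha d_4=d_5=0$.
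\end{lemma}

\begin{proof}
Regard $\theta$ as a variable, and put $u=2\cos\theta$. For a sublist $B$ of $W_3(\theta)$, both $w_B/\sin\theta$ and $s_B/\sin\theta$ are integer polynomials in $u$. So $\Amp(W_3(\theta))=\mathcal R(u)$ is a rational function. It belongs to a finite dimensional space that does not depend on $V$ or $N$. If $\mathcal R\not\equiv0$, the number of $\theta\in(0,\pi)$ at which one of
\[A(\theta),\quad A(3\theta),\quad A(9\theta),\quad \mathcal R(2\cos\theta),\quad\mathcal R(2\cos3\theta)\]
vanishes is thus bounded by an absolute constant. For $M\ge M_0$ some $3$-triple avoids these values, and \eqref{eq:sigma} contradicts Lemma \ref{lem:key}(i). Hence $\mathcal R\equiv0$.

We examine $\mathcal R$ at the three roots of the irreducible polynomial $u^3-2u-2$. Two of them are not real, so none corresponds to $\theta\in\pi\Q$. Consider an inner edge. One of its sides, $B$, contains at most one of the waves $-3\theta,(-3\theta)'$. Let $B$ contain $m$ copies of $\theta$ and $m'$ copies of $\theta'$.

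If $B$ contains one of $-3\theta,(-3\theta)'$, then $1\le m+m'\le5$. In this case $(w_B\pm s_B)/\sin\theta$ are integer polynomials of degree two, which do not vanish at the roots. Otherwise $2\le m+m'\le6$, and up to sign these polynomials are
\[\frac{\sin(m+m')\theta}{\sin\theta}\pm(m-m').\]
For $m+m'\le3$ they have degree one or two. For $m+m'=5$ they are $u^2(u^2-3)$ and $(u^2-1)(u^2-2)$. For $m+m'=6$ both are $u(u^2-1)(u^2-3)$. For $m+m'=4$ they are $u^3-2u\pm(m-m')$.

So $G_B$ is singular at the roots only for the six sublists with $\{m,m'\}=\{1,3\}$ and no other waves. All six have the same $G_B$, with a simple pole. Any two of them intersect, are not nested, and do not cover $W_3(\theta)$, so no tree contains two of them. Cut each tree along its singular edge. At a root $\sin4\theta=2\sin\theta$, and $\Amp$ does not change when $\pi$ is added to all angles. Hence the residue of $\mathcal R$ is a nonzero multiple of $\Amp(W')\Amp(W'')$, where
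\[W'=(\theta,\theta,\theta,\theta',-4\theta),\qquad W''=(\theta',\theta',-3\theta,(-3\theta)',4\theta).\]

Write $\Gamma(W)$ for the sum of $G$ over all pairs in $W$. By Lemma \ref{lem:tree}(ii), each of these two lists has $\Amp(W)=d_5+\alpha d_4\Gamma(W)$. From \eqref{eq:pair} and $u^3=2u+2$ we compute
\begin{align*}
\Gamma(W')&=3\cot^2\theta-3-\frac{1+2\cos3\theta}{2\sin^2\theta}=\frac{6u^2+2u-18}{4-u^2},\\
\Gamma(W'')&=\cot^2\theta-1-\frac{4\cos2\theta+\cos\theta}{2\sin\theta\sin3\theta}-\frac{1-\cos5\theta}{2\sin^2\theta}=\frac{2u^2+2u-14}{4-u^2}.
\end{align*}
Both are irrational elements of a cubic field, so each takes three distinct values at the three roots. If $\alpha d_4\ne0$, each of $\Amp(W')$, $\Amp(W'')$ vanishes at no more than one root, and $\mathcal R$ has a pole at a remaining root. Thus $\alpha d_4=0$. The residue is then a nonzero multiple of $d_5^2$, so $d_5=0$.
\end{proof}

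\subsection{Approximation argument}

We now show that the contact of $V$ with $V_T$ can always be improved.

\begin{lemma}\label{lem:approx}
Let $N\nmid55440$, let the chain be integrable, and let $\alpha\neq0$. If $m\ge6$ and $d_4=\dots=d_{m-1}=0$, then $d_m=0$.
\end{lemma}

\begin{proof}
Fix a $2$-triple. We first treat the Toda chain $h_T$. It has the integral
\[Q=\frac1N\sum_j\Big((p_j+p_{j+1})V_T'(r_j)+\frac\alpha3p_j^3\Big),\]
which is invariant under the shift and odd under the reflection. Its quadratic part is $Q_2=\sum_\theta2\cos\theta\,a_\theta a_{-\theta}$, and $Q_2|_E=2\sum L_i\sin2\theta_i$. Since $h_T$ and $Q$ commute, the Birkhoff procedure normalizes them simultaneously up to degree $m+1$. At each step we take the unique generator with no component commuting with both $h_2$ and $Q_2$. The resulting map $\Psi_T$ then commutes with the symmetries. Up to degree $m+1$, the function $h_T\circ\Psi_T$ commutes with $h_2$ and $Q_2$. By Lemma \ref{lem:triple}(iii), it has no phase dependent terms on $E$ up to that degree. It has no cubic terms at all, since no pair is on shell.

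Suppose that $d_m\ne0$. We have
\[h\circ\Psi_T=h_T\circ\Psi_T+\frac1N\sum_j\Big(d_m\frac{r_j^m}{m!}+d_{m+1}\frac{r_j^{m+1}}{(m+1)!}\Big)\circ\Psi_T+O(|a|^{m+2}).\]
As there are no cubic terms, removing the non-resonant terms of degrees $m$ and $m+1$ leaves the resonant ones unchanged. By Lemma \ref{lem:nf}, there is a convergent normal form $K$ with these terms. Put $n=\lceil m/2\rceil$. Then $K|_E$ has no phase dependent terms of degree less than $2n$.

Consider a phase dependent resonant monomial of degree $2n$ on $E$, with list $W$. Let $W!$ be the product of the factorials of the multiplicities in $W$. By \eqref{eq:rec}, the quadratic part of $r_j\circ\Psi_T$ is given by $\rho_B=\alpha G_B$. So the coefficient of the monomial in $K$ is
\begin{equation}\label{eq:coef}
\frac{d_m}{W!}\quad(m\text{ even}),\qquad \frac{d_{m+1}+\alpha d_m\Gamma(W)}{W!}\quad(m\text{ odd}).
\end{equation}

The lists contributing to $c_{n,\mu_1}$ consist of $W_2(\theta)$ and $t=n-3$ opposite pairs. On $L=0$, an opposite pair in the $i$-th mode gives the factor $s_iJ_i/2$. If $m$ is even, all the coefficients \eqref{eq:coef} have the same sign, so $\mu_1\in\Sigma_n$.

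Let $m$ be odd, so that $t\ge1$. Summing \eqref{eq:pair} over pairs gives
\[\Gamma(W)=\frac14\Big(\sum_W\frac1{\sin\varphi}\Big)^2+\frac14\Big(\sum_W\cot\varphi\Big)^2-\frac12\sum_W\frac1{\sin^2\varphi}-n(n-1)+\sum_{\text{opp}}\frac1{\sin^2\varphi},\]
where the last sum is over all opposite pairs $(\varphi,-\varphi)$ in $W$. Adding opposite pairs does not change the first two sums. Let $i\in\{1,2\}$, and add to $W_2(\theta)$ exactly $t_1$ pairs $\pm\theta_i$ and $t_2$ pairs $\pm\theta_i'$, with $t_1+t_2=t$. Two waves of this mode already occur $3-i$ times each, so
\[\Gamma(W)=C+\frac{t_1^2+t_2^2+(2-i)t}{s_i^2},\]
with $C$ independent of $i,t_1,t_2$. Now sum over $t_1$ with the weights $1/W!$. The coefficient of $J_i^tX_1^2X_2^*$ on $L=0$ is a nonzero multiple of
\[d_{m+1}+\alpha d_m\big(C+\lambda_i/s_i^2\big),\]
where $\lambda_i$ is a positive rational number. If this vanished for both $i=1$ and $i=2$, then $s_2^2/s_1^2=2+2\cos2\theta_1$ would be rational. This is false, as $e^{2\ii\theta_1}$ has order at least $13$. So again $\mu_1\in\Sigma_n$.

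The number $e^{2\ii\theta_2}$ also has order at least $13$, and the same reasoning gives $\mu_2\in\Sigma_n$. As all $A(\theta_i)=\alpha^2>0$, this contradicts Lemma \ref{lem:key}(ii).
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:main}}

Toda chains are integrable by \cite{Fl,He}. For the converse, choose $N_0>55440$ so large that every $N\ge N_0$ has a prime power divisor $M\ge M_0$. Suppose that $N\geq N_0$, that \eqref{eq:nondeg} holds and that the chain is integrable.

Theorem \ref{thm:explicit}(a) gives $d_4^2=\alpha^2d_4$, and Lemma \ref{lem:eight} gives $\alpha d_4=d_5=0$. Hence $d_4=d_5=0$, and \eqref{eq:nondeg} implies $\alpha\ne0$. By Lemma \ref{lem:approx} and induction, all the $d_m$ vanish. Since $V$ is analytic, $V=V_T$. \qed

\end{document}
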